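\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks[1]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}\newcommand{\cR}{\mathcal R}\newcommand{\cM}{\mathcal M}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\title[Logarithmic delay of fronts in periodic media]{Logarithmic delay and
convergence to pulsating fronts for ignition and bistable equations in periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
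\begin{abstract}
We determine, up to an error $o(1)$, how solutions with compactly supported
data spread in periodic reaction--advection--diffusion equations in dimension
$n\ge2$. The reaction is of ignition type, or of bistable type with planar
fronts of positive speed. Along every ray in an open set of directions of full
measure, the solution converges to one pulsating front. This front reaches $x$
at time $\tau(x)+k(x)\log|x|+s_\infty(x)+o(1)$, where $\tau$ is given by the
Freidlin--G\"artner formula and $k>0$ is computed from a cell problem.
In every direction the delay is $O(\sqrt{|x|})$. The front speed need not be
convex, so $\tau$ may be nonsmooth. The proof adapts a recent comparison method
for viscous Hamilton--Jacobi equations: $\tau$ is replaced by smooth profiles
that touch it along the chosen ray, and their gradients select the direction of
the front.
\end{abstract}
\maketitle
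\tableofcontents

\section{Introduction}
\subsection{Setting and main idea}
Let $n\ge2$ and $\T^n=\R^n/\Z^n$. For symmetric matrices we write
$S[\xi,\xi']=\xi^TS\xi'$ and $S:S'=\operatorname{tr}(SS')$. Repeated indices are
summed. We study
\begin{equation}\label{eq:rd}
 u_t=\cA u+f(x,u)\quad\text{in }(0,\infty)\times\R^n,\qquad
 \cA u=\dv(aDu)-q\cdot Du=a_{ij}u_{x_ix_j}+b_iu_{x_i}.
\end{equation}
For some $\alpha\in(0,\frac14)$ and $\gamma>0$, the coefficients satisfy
\begin{equation}\tag{H}\label{H}
\begin{gathered}
 a,q\in C^\infty(\T^n),\quad a=a^T>0,\quad \dv q=0,\quad \textstyle\int_{\T^n}q=0,
 \quad f\in C^\infty(\T^n\times\R),\\
 f(y,0)=f(y,1)=0,\qquad f_u\le0\ \text{ for }u\le2\alpha,\qquad
 f_u\le-\gamma\ \text{ for }u\ge1-2\alpha .
\end{gathered}
\end{equation}
For $p\in\R^n\setminus\{0\}$ and $(s,y)\in\R\times\T^n$, put
$\nabla=D_y-p\,\partial_s$ and
$\cA_p=a_{ij}(y)\nabla_i\nabla_j+b_i(y)\nabla_i$.
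A \emph{pulsating front} for $p$ is a pair $(c,\Phi)$, with $c>0$ and
$\Phi\in C^\infty(\R\times\T^n)$, such that
\begin{equation}\label{eq:front}
 c\,\Phi_s=\cA_p\Phi+f(y,\Phi),\qquad \Phi_s>0,\qquad
 \Phi(-\infty,\cdot)=0,\qquad \Phi(+\infty,\cdot)=1.
\end{equation}
Then $\Phi(ct-p\cdot x,x)$ solves \eqref{eq:rd}. We assume that
\begin{equation}\tag{F}\label{F}
 \text{there is a pulsating front for every }p\ne0 .
\end{equation}
This is automatic for ignition nonlinearities; see Section~\ref{subsec:scope}.
The initial datum $u_0=u(0,\cdot)$ is measurable, and
\begin{equation}\tag{I}\label{I}
 0\le u_0\le1,\qquad \operatorname{supp}u_0\text{ is compact},\qquad
 u(t,\cdot)\to1\ \text{locally uniformly as }t\to\infty .
\end{equation}

The first result describes how the front depends on $p$ and solves a second
cell problem.

\begin{theorem}\label{thm:cell}
Assume \eqref{H} and \eqref{F}. For each $p\ne0$ there is exactly one front
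$(c(p),\Phi(\cdot,\cdot;p))$ with $\int_{\T^n}\Phi(0,y;p)\dd y=\frac12$.
It is smooth in $p$, and $c$ is positively $1$-homogeneous. Write
$\Phi_\xi=\xi\cdot D_p\Phi$, and define an operator $\cL_p$ and a symmetric
matrix $G$ by
\[
 \cL_p=c(p)\partial_s-\cA_p-f_u(y,\Phi),\qquad
 G[\xi,\xi]=a[\xi,\xi]\Phi_s-2a[\xi,\nabla\Phi_\xi]-(b\cdot\xi)\Phi_\xi .
\]
There are a unique constant matrix $B(p)$ and a unique matrix-valued function
$\Psi(s,y;p)$ such that
\begin{equation}\label{eq:cell}
 \cL_p\Psi+G=B(p)\Phi_s,\qquad \Psi(\pm\infty,\cdot\,;p)=0,\qquad
 \int_{\T^n}\Psi(0,y;p)\dd y=0 .
\end{equation}
Both are symmetric and smooth in $p$. Moreover, $B(p)[\xi,\xi]>0$ whenever
$\xi\ne0$ and $\xi\cdot Dc(p)=0$.
\end{theorem}

Let $\Sigma=\{p:c(p)=1\}$ and
\begin{equation}\label{eq:tau}
 \tau(x)=\max_{p\in\Sigma}x\cdot p=\max_{|e|=1}\frac{x\cdot e}{c(e)} .
\end{equation}
The set $\{\tau\le1\}$ is the Wulff shape of $c$. Call $x\ne0$ \emph{regular} if
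the first maximum is attained at a single point $p$, and $D^2c(p)$ is positive
definite on the tangent space $T_p\Sigma$. Let $\cR$ be the set of regular points.

\begin{theorem}\label{thm:regular}
The set $\cR$ is an open cone whose complement has measure zero. On $\cR$ the
function $\tau$ is smooth, $c(D\tau)=1$, and $Dc(D\tau(x))=x/\tau(x)$. The
$0$-homogeneous function
\begin{equation}\label{eq:k}
 k(x)=\tau(x)\,B(D\tau(x)):D^2\tau(x)
\end{equation}
is smooth and strictly positive on $\cR$.
\end{theorem}

We can now state the main theorem.

\begin{theorem}\label{thm:main}
Assume \eqref{H}, \eqref{F} and \eqref{I}.
\begin{enumerate}
\item[(i)] There is a continuous $0$-homogeneous function $s_\infty:\cR\to\R$
such that, for every closed cone $\Gamma\subset\cR\cup\{0\}$,
\[
 \lim_{\substack{|x|\to\infty\\x\in\Gamma}}\ \sup_{t\ge0}\,
 \Bigl|u(t,x)-\Phi\bigl(t-\tau(x)-k(x)\log|x|-s_\infty(x),\,x;\,D\tau(x)\bigr)\Bigr|=0 .
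\]
\item[(ii)] For each $\mu\in(0,1)$ there is $C$ such that, in every direction,
\[
 u(t,x)=\mu\ \text{ and }\ |x|\ge C\quad\Longrightarrow\quad
 \tau(x)-C\le t\le\tau(x)+C\sqrt{|x|}.
\]
\end{enumerate}
\end{theorem}

Thus, along a regular unit vector $e$, each level set lies at distance
$(t-k(e)\log t)/\tau(e)+O(1)$ from the origin. After the rescaling
$(t,x)\mapsto(t/\varepsilon,x/\varepsilon)$, the error in the position of the
front has exact order $\varepsilon|\log\varepsilon|$. If $a=I$, $q=0$ and
$f=f(u)$, then $c(p)=c_*|p|$ and $\Phi_\xi=0$ for $\xi\perp p$. Hence
$B[\xi,\xi]=|\xi|^2$ for these $\xi$, and \eqref{eq:k} gives the classical value
$k=(n-1)/c_*^2$.

The method comes from Qin's proof \cite{Qin} of the rate
$\varepsilon|\log\varepsilon|$ in the homogenization of viscous Hamilton--Jacobi
equations. There the nonsmooth limit is replaced by smooth Hopf--Lax profiles
that touch it at the target. The corrector is evaluated at the gradient of a
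profile, and the logarithm is the integral of an error of order $1/t$.
In our problem $\tau$ is the Hopf--Lax kernel and $\Phi$ is the corrector.
For a smooth function $T$, the function
\[
 w=\Phi(t-T(x),x;DT(x))+D^2T(x):\Psi(t-T(x),x;DT(x))
\]
solves \eqref{eq:rd} up to smaller terms and the error $E[T]\,w_t$, where
\begin{equation}\label{eq:E}
 E[T]=1-c(DT)+B(DT):D^2T .
\end{equation}
On $\cR$ we have $E[\tau]=k/\tau$, whose integral along a ray is $k\log\tau$.

Three additions turn this into an asymptotic formula. The second corrector
$\Psi$ identifies the error of order $1/t$ exactly. Two smooth profiles
$\tau_\pm$, equal to $\tau$ near a given regular ray, then locate the front up to
a bounded error, although $c$ may be nonconvex. Finally, we restart the
comparison at a late time, with a profile built from a viscous Hamilton--Jacobi
equation for the remaining phase. Section~\ref{sec:prelim} proves
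Theorems~\ref{thm:cell} and~\ref{thm:regular}, and Section~\ref{sec:proof} proves
Theorem~\ref{thm:main}.

\subsection{History of the problem}
In homogeneous media, Fife and McLeod \cite{FM} proved convergence to bistable
fronts on the line, and Aronson and Weinberger \cite{AW} found the spreading
speed in $\R^n$. The delay $\frac{n-1}{c_*}\log t$ goes back to Uchiyama
\cite{Uchiyama}. Convergence with a shift depending on the direction was obtained
by Yagisita \cite{Yagisita} and Roussier \cite{Roussier} for nearly radial data,
and by Roquejoffre and Roussier-Michon \cite{RR} in general. Matano, Mori and
Nara \cite{MMN} studied an anisotropic equation that does not depend on $x$.

For Fisher--KPP nonlinearities, logarithmic delays are due to Bramson
\cite{Bramson} and G\"artner \cite{Gartner}; see also \cite{RRR}. They were
extended to periodic media by Hamel, Nolen, Roquejoffre and Ryzhik \cite{HNRR} on
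the line and by Shabani \cite{Shabani} in higher dimensions. These results rest
on the linearization at $u=0$, which does not determine the speed under \eqref{H}.

For ignition and bistable equations in periodic media, pulsating fronts were
constructed in \cite{Xin,BH02,DHZ,Ducrot,GR}, among other works. Barles and
Souganidis \cite{BS} studied the limiting geometric motion. The formula
\eqref{eq:tau} of G\"artner and Freidlin \cite{GF} was extended beyond the KPP
class by Weinberger \cite{Weinberger} and Rossi \cite{Rossi}. It locates the level
sets with an error $o(t)$. Guo, Hamel and Rossi \cite{GHR} showed that pulsating
fronts appear in the solution along some sequences of times and points. These
are the closest results to ours. To our knowledge, neither the size of the delay
nor convergence along a ray was known for these equations when $n\ge2$.

Several of our tools are adapted from earlier work. Continuity of fronts in the
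direction was proved by Alfaro and Giletti \cite{AG}, and differentiability in the
bistable case by Guo \cite{Guo}, following the Fredholm approach of \cite{DHZ}.
Lemma~\ref{lem:rigid} is a form of the sliding argument of Berestycki and Hamel
\cite{BH02,BH12}. We include proofs in the form needed here. The barriers use the
device of \cite{FM}. Following a perturbed front by a parabolic equation for its
phase is an idea found in Matano and Nara \cite{MN}. The proof that $B$ is positive
is modeled on the proof in \cite{Qin} that the effective Hessian is positive.

\subsection{What is covered and what remains}\label{subsec:scope}
Suppose that $f$ is smooth, $f=0$ for $u\le u_*$, $f>0$ for $u_*<u<1$, and
$f(y,1)=0>f_u(y,1)$, where $u_*\in(0,1)$. After a suitable extension to $u>1$, it
satisfies \eqref{H}. Berestycki and Hamel \cite{BH02} proved that, for $a$ and $q$
as in \eqref{H}, there is then a time-increasing pulsating front of positive speed
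in every direction. So Theorem~\ref{thm:main} applies to all these ignition
equations. For bistable $f$, \eqref{F} is a real restriction, because propagation
can be blocked. The last condition in \eqref{I} holds if $u_0$ is close enough to
$1$ on a large enough ball, by the subsolutions of Section~\ref{subsec:bounds}.

On the closed null set of nonregular directions, which contains any corners of
the Wulff shape, we prove only part~(ii). We do not know whether that bound is
attained. We also do not treat monostable reactions, unbounded initial supports,
or the regularity of $s_\infty$ beyond continuity.

\section{Preliminary results}\label{sec:prelim}
For $c>0$, the change of variables $(s,y)=(ct-p\cdot x,x)$ takes $\partial_t-\cA$
to $c\partial_s-\cA_p$. We use interior estimates, Harnack's inequality and the
strong maximum principle through this change. Every point of $\R\times\T^n$ has
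representatives with $t$ arbitrarily negative. Hence the strong maximum principle
gives conclusions on the whole cylinder.

\subsection{Proof of the theorem on the cell problems}
By \eqref{H}, there is a smooth $\chi:\T^n\to\R^n$ with $\cA(y_i+\chi_i)=0$.
For $\hat s=s-p\cdot\chi(y)$ we then have
\[
 (c\partial_s-\cA_p)F(\hat s)=cF'(\hat s)-a[\nabla\hat s,\nabla\hat s]\,F''(\hat s).
\]
Given $\lambda>0$, we define two weights of the form $F(\hat s)$, with $F$ smooth,
$0<F\le1$, and $F(r)=e^{\lambda r}$ for $r\le-1$. For $r\ge1$, the weight
$\omega_\lambda$ has $F(r)=e^{-\lambda r}$, and the weight $\Omega_\lambda$ has
$F(r)=1$. The letter $R$ always denotes a number larger than
$1+\sup|p\cdot\chi|$. Consider potentials with
\begin{equation}\label{eq:V}
 V\le0\ \text{ where }s\le-R,\qquad V\le-\gamma\ \text{ where }s\ge R .
\end{equation}
If $(p,c)$ stays in a compact set with $c>0$ and $\lambda$ is small, there is
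$\epsilon_\lambda>0$ such that both weights satisfy
\begin{equation}\label{eq:weight}
 (c\partial_s-\cA_p-V)F(\hat s)\ge\epsilon_\lambda F(\hat s)\qquad(|s|\ge R).
\end{equation}
On $\{s\le-R\}$ this remains true when $c$ is increased.

\begin{lemma}\label{lem:tails}
Let $v$ be bounded and smooth on one of the half-spaces
$\{\pm s\ge R\}\subset\R\times\R^n$. Suppose that $v\le0$ on its boundary and
$\limsup_{|s|\to\infty}\sup_yv\le0$. Suppose also that, at points where $v>0$, we
have \eqref{eq:V} and $(c\partial_s-\cA_p-V)v\le0$. Then $v\le0$.
\end{lemma}
\begin{proof}
Otherwise $v-\delta\omega_\lambda$ has a positive supremum for some $\delta>0$.
For small $\delta'>0$, the function $v-\delta\omega_\lambda-\delta'\sqrt{1+|y|^2}$
has a positive maximum in a strip $R<|s|\le R'$ independent of $\delta'$. At that
point $(c\partial_s-\cA_p-V)(v-\delta\omega_\lambda)\ge-C\delta'$. This contradicts
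\eqref{eq:weight} as $\delta'\to0$.
\end{proof}

Let $\Phi$ be a front, and choose $R$ so that $\Phi\le\alpha$ for $s\le-R$ and
$\Phi\ge1-\alpha$ for $s\ge R$. Apply the lemma to $\Phi-C\omega_\lambda$ and
$1-\Phi-C\omega_\lambda$, and then use interior estimates. For small $\lambda$,
\begin{equation}\label{eq:decay}
 \Phi-\mathbf 1_{\{s>0\}}\text{ and all derivatives of }\Phi\text{ are }O(e^{-\lambda|s|}).
\end{equation}
Next, let $v_1,v_2$ be $[0,1]$-valued solutions of the differential equation in
\eqref{eq:front}. Suppose that $v_1\le\alpha$ for $s\le-R$, that $v_2\ge1-\alpha$
for $s\ge R$, and that $v_1(-\infty,\cdot)=0$ and $v_2(+\infty,\cdot)=1$
uniformly. The lemma, applied to $v_1-v_2$, gives
\begin{equation}\label{eq:slide}
 v_1\le v_2\ \text{ for }|s|\le R\quad\Longrightarrow\quad v_1\le v_2\ \text{ everywhere}.
\end{equation}

\begin{lemma}\label{lem:rigid}
Let $(c,\Phi)$ be a front for $p$, and let $v:\R\times\R^n\to[0,1]$ solve
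$cv_s=\cA_pv+f(y,v)$. Then $v$ is a translate of $\Phi$ in $s$ in each of these cases:
\begin{enumerate}
\item[(a)] $v$ is periodic in $y$, $v\not\equiv1$, and $v(+\infty,\cdot)=1$ uniformly;
\item[(b)] $v$ lies between two translates of $\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put $\Phi_h=\Phi(\cdot-h,\cdot)$. Since $v>0$, \eqref{eq:slide} gives
$\Phi_h\le v$ for large $h$. Since $v\not\equiv1$, there is a least such $h$. If
$\Phi_h\not\equiv v$, then $\Phi_h<v$. Take $R$ so large that \eqref{eq:slide}
applies to $\Phi_{h-1}$ and $v$. The strict inequality on $\{|s|\le R\}$ survives a
small decrease of $h$, and \eqref{eq:slide} contradicts minimality.

(b) Fix $m\in\Z^n$ and put $v^h(s,y)=v(s+h,y+m)$. Let $h$ be the least nonnegative
number such that $v^{h'}\ge v$ for all $h'\ge h$. Suppose that $h>0$. Since $v_s$
is bounded, \eqref{eq:slide} forces $\inf_{|s|\le R}(v^h-v)=0$ for large $R$. A
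limit $\bar v$ of lattice translates of $v$ then satisfies $\bar v^h\ge\bar v$,
with equality at some point. The strong maximum principle and uniqueness for the
Cauchy problem give $\bar v^h\equiv\bar v$. Hence
$\bar v(s,y)=\bar v(s+jh,y+jm)\to1$ as $j\to\infty$. This is impossible, because
$\bar v$ lies between two translates of $\Phi$. So $h=0$ for every $m$. Thus $v$ is
periodic, and (a) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cell}]
We prove continuity in $p$, invert the linearized operator, and then deduce
smoothness and positivity. Let $X$ be the space of smooth functions on
$\R\times\T^n$ for which all the norms
$\|v\|_j=\max_{|\beta|\le j}\sup e^{\lambda|s|}|\partial^\beta v|$ are finite.
Here $\lambda$ is small, locally uniformly in $p$.

\textit{Step 1. Uniqueness and continuity.}
Fix a front $(c_0,\Phi_0)$ for $p_0$ and $\delta\in(0,c_0/2)$. We may assume that
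\eqref{eq:decay} holds for $\Phi_0$ with $2\lambda$. Put $c^\pm=c_0\pm\delta$ and
$\Phi^\pm=\Phi_0\pm\eta\Omega_\lambda$, with $0<\eta\le\alpha$. Then
\[
 \pm\bigl[c^\pm\Phi^\pm_s-\cA_p\Phi^\pm-f(y,\Phi^\pm)\bigr]
 =\delta\,\partial_s\Phi_0+\eta(c^\pm\partial_s-\cA_p-V)\Omega_\lambda
 +O(|p-p_0|e^{-2\lambda|s|}),
\]
where $V$ is an average of $f_u$ and satisfies \eqref{eq:V} for large $R$. Use
\eqref{eq:weight} for $|s|\ge R$ and $\partial_s\Phi_0>0$ for $|s|\le R$. The right
side is nonnegative if first $\eta$ and then $|p-p_0|$ are small. Thus
$\Phi^\pm(c^\pm t-p\cdot x,x)$ are a supersolution and a subsolution of \eqref{eq:rd}.

Let $(c,\Phi)$ be any front for such a $p$. Since $\sup\Phi^-<1$ and $\Phi^-<0$ for
very negative $s$, a translate of $\Phi$ lies above $\Phi^-$. Comparison as
$t\to\infty$ gives $c\ge c^-$. Lemma~\ref{lem:tails} now gives
$\Phi\le Ce^{\lambda s}$. So a translate of $\Phi$ lies below $\Phi^+$, and
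$c\le c^+$. Hence the speed is unique and continuous in $p$. The profile is unique
up to translation by Lemma~\ref{lem:rigid}(a). Homogeneity follows by rescaling $s$.

Let $p_j\to p_0$, and translate the fronts so that $\min_y\Phi_j(0,y)=1-\alpha$.
Lemma~\ref{lem:tails} gives $1-\Phi_j\le Ce^{-\lambda s}$ uniformly in $j$. By
Lemma~\ref{lem:rigid}(a), every locally smooth limit of $\Phi_j$ is the translate of
$\Phi_0$ with this normalization. The convergence is uniform by monotonicity, so it
also holds with the normalization in the theorem. Therefore $R$, and the constants
in \eqref{eq:decay} with $2\lambda$, are locally uniform in $p$. It follows that
$\Phi(\cdot;p)-\Phi(\cdot;p_0)\to0$ in $X$ as $p\to p_0$.

\textit{Step 2. The linear problem.}
Write $\phi=\Phi_s$, so that $\cL_p\phi=0$. We first note that, on $\R\times\T^n$,
\begin{equation}\label{eq:kernel}
 \cL_pv\le0\ \text{ and }\ v(\pm\infty,\cdot)=0\quad\Longrightarrow\quad v\in\R\phi .
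\end{equation}
Indeed, let $m=\max_{|s|\le R}v/\phi$. Lemma~\ref{lem:tails} gives $v\le m\phi$
everywhere, and the strong maximum principle gives equality.

We claim that for each $h\in X$ the problem
\begin{equation}\label{eq:linear}
 \cM_p(v,\nu):=\cL_pv+\nu\phi=h,\qquad \int_{\T^n}v(0,y)\dd y=0
\end{equation}
has a unique solution $(v,\nu)\in X\times\R$, and that, locally uniformly in $p$,
\begin{equation}\label{eq:inverse}
 \|v\|_j+|\nu|\le C_j\|h\|_j\qquad(j\ge0).
\end{equation}
If $h=0$, we may change signs so that $\nu\ge0$. Then \eqref{eq:kernel} gives
$\nu=0$ and $v=0$. This proves uniqueness, even among functions $v$ that merely
tend to zero as $|s|\to\infty$.

For existence, choose a smooth compactly supported $\zeta(s)\ge0$ so large on
$[-R,R]$ that $\cL^0=\cL_p+\zeta$ satisfies
$\cL^0\omega_\lambda\ge\epsilon_\lambda\omega_\lambda$ everywhere. Let $X^0$ be the
Banach space of continuous functions with finite norm $\|\cdot\|_0$. For $g\in X^0$,
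solve $\cL^0v=g$ in the variables $(t,x)$ with zero data at time $-j$, and let
$j\to\infty$. Comparison gives a solution with $|v|\le C\|g\|_0\omega_\lambda$.
Since $e^{-\epsilon_\lambda t}\omega_\lambda$ is a supersolution, there is only one
solution that is $O(\omega_\lambda)$. In particular $v$ is periodic in $y$. By
interior H\"older estimates, $g\mapsto\zeta v$ is compact on $X^0$. So the map
\[
 (g,\nu)\longmapsto\Bigl(g-\zeta v+\nu\phi,\ \int_{\T^n}v(0,y)\dd y\Bigr)
\]
is a compact perturbation of the identity on $X^0\times\R$. It is injective by the
uniqueness just proved, hence surjective.

Suppose that \eqref{eq:inverse} fails for $j=0$. Then there are $p_i\to p$ and
solutions with $\|v_i\|_0+|\nu_i|=1$ and $\|h_i\|_0\to0$. Every local limit solves
the homogeneous problem. Hence $\nu_i\to0$, and $v_i\to0$ on $\{|s|\le R\}$.
Lemma~\ref{lem:tails} and \eqref{eq:weight} give $\|v_i\|_0\to0$, a contradiction.
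The cases $j\ge1$ follow by applying interior $L^r$ estimates successively to the
derivatives of $v$.

\textit{Step 3. Smooth dependence.}
Let $v=\Phi(\cdot;p)-\Phi(\cdot;p_0)$ and $\nu=c(p)-c(p_0)$. With
$\Phi_0=\Phi(\cdot;p_0)$,
\[
 \cM_{p_0}(v,\nu)=(\cA_p-\cA_{p_0})\Phi(\cdot;p)-\nu v_s
 +\bigl[f(y,\Phi_0+v)-f(y,\Phi_0)-f_u(y,\Phi_0)v\bigr].
\]
By Step~1, the last two terms have $j$-th norm $o(|\nu|+\|v\|_j)$. So
\eqref{eq:inverse} gives $\|v\|_j+|\nu|\le C_j|p-p_0|$. A second use of
\eqref{eq:inverse} gives differentiability, with
\begin{equation}\label{eq:first}
 \cL_p\Phi_\xi+(\xi\cdot Dc)\phi=-2a[\xi,\nabla\phi]-(b\cdot\xi)\phi .
\end{equation}
Suppose that $c$, $\Phi$ and $h$ are of class $C^m$ in $p$, in all the norms of $X$.
The identity $\cM_p^{-1}-\cM_{p'}^{-1}=\cM_p^{-1}(\cM_{p'}-\cM_p)\cM_{p'}^{-1}$ and
\eqref{eq:inverse} show, by induction on $m$, that $\cM_p^{-1}h$ is of class $C^m$.
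Applied to \eqref{eq:first}, this makes $c$ and $\Phi$ of class $C^{m+1}$. They are
therefore smooth. The same argument with $h=-G$ gives $\Psi$ and $B$.

\textit{Step 4. Bounds in terms of $\phi$.}
Two points $(s,y)$ and $(s',y')$ with $|s-s'|\le1$ have representatives with
$|x-x'|\le C$ and $1\le t-t'\le C$. Harnack's inequality gives
\begin{equation}\label{eq:harnack}
 \phi(s',y')\le C\phi(s,y)\qquad(|s-s'|\le1).
\end{equation}
By interior estimates, all $(s,y)$-derivatives of $\phi$ are $O(\phi)$.
Put $g=\phi^{2/3}\omega_\lambda^{1/3}$, so that $\phi\le Cg$. Since
$F\mapsto e^{-F}\cL_pe^F$ is concave, $\cL_pg\ge\frac13\epsilon_\lambda g$ for
$|s|\ge R$. Suppose that $h$ and its derivatives are $O(g)$. Then
Lemma~\ref{lem:tails}, \eqref{eq:harnack} and interior estimates give the same
bounds for the solution $v$ of \eqref{eq:linear}. We apply this to \eqref{eq:first}
and then to \eqref{eq:cell}. Locally uniformly in $p$,
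\begin{equation}\label{eq:twothirds}
 |D_p\Phi|+|\Psi|+|\Psi_s|\le C\phi^{2/3}e^{-\lambda|s|/3}.
\end{equation}

\textit{Step 5. Positivity of $B$.}
Let $\xi\ne0$ and $\xi\cdot Dc=0$, and put $\psi=\Phi_\xi/\phi$. Since $\cL_p\phi=0$,
\[
 \cL_p(\tfrac12\phi\psi^2)=\psi\,\cL_p(\phi\psi)-\phi\,a[\nabla\psi,\nabla\psi].
\]
Together with \eqref{eq:first} and \eqref{eq:cell}, this gives
\[
 \cL_p\bigl(\Psi[\xi,\xi]+\tfrac12\phi\psi^2\bigr)
 =\phi\,\bigl(B[\xi,\xi]-a[\xi-\nabla\psi,\xi-\nabla\psi]\bigr).
\]
By \eqref{eq:twothirds}, $\phi\psi^2\to0$ as $|s|\to\infty$. If $B[\xi,\xi]\le0$,
then \eqref{eq:kernel} forces the right side to vanish, so $\nabla\psi=\xi$. Now
\eqref{eq:first} reduces to $c\phi\psi_s=0$. Thus $D_y\psi=\xi$, which contradicts
periodicity.
\end{proof}

\subsection{Proof of the theorem on regular directions}
\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Since $p\cdot Dc(p)=c(p)>0$, the set $\Sigma$ is a smooth compact hypersurface.
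If $p$ is a maximizer in \eqref{eq:tau}, then $x=\tau(x)Dc(p)$ and $D^2c(p)\ge0$ on
$T_p\Sigma$. This form is positive definite exactly when $p$ is a regular point of
the Gauss map $Dc/|Dc|$ of $\Sigma$. By Sard's theorem, this holds for all
maximizers for almost every $x$. The convex function $\tau$ is differentiable
almost everywhere, and at such points the maximizer is unique. So $\cR$ has full
measure.

Let $x_0\in\cR$. For $x$ near $x_0$, all maximizers lie in a neighborhood on which
the Gauss map is a diffeomorphism. Hence $x\in\cR$, the maximizer $p(x)$ is smooth,
and $D\tau=p(x)$. The matrix $D^2\tau=Dp$ is nonnegative, and its range is
$T_p\Sigma=Dc(p)^\perp$. Theorem~\ref{thm:cell} gives $k>0$.
\end{proof}

\section{Proof of the asymptotic formula}\label{sec:proof}
\subsection{Preparations for the comparison}
Write $\cP w=w_t-\cA w-f(x,w)$. Fix a compact set $\cK\subset\R^n\setminus\{0\}$.
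By Section~\ref{sec:prelim}, used with $2\lambda$ in place of $\lambda$, the
following holds for small $\lambda$ and all $p$ near $\cK$. The functions
$\Phi-\mathbf 1_{\{s>0\}}$ and $\Psi$, and all derivatives of $\Phi$ and $\Psi$ in
$(s,y,p)$, are $O(e^{-2\lambda|s|})$. By \eqref{eq:twothirds} and Young's inequality,
\begin{equation}\label{eq:young}
 A\bigl(|D_p\Phi|+|\Psi|+|\Psi_s|\bigr)\le\delta\,\Phi_s+C\delta^{-2}A^3e^{-2\lambda|s|}
 \qquad(A,\delta>0).
\end{equation}
Put $\rho(s)=\min\{1,e^{\lambda s}\}$, which is comparable to $\Omega_\lambda$.
Given smooth functions $T(x)$ and $Z(t)$, let
\begin{equation}\label{eq:W}
 s=Z(t)-T(x),\qquad W=\Phi(s,x;DT(x))+D^2T(x):\Psi(s,x;DT(x)),
\end{equation}
and write $W_s=\Phi_s+D^2T:\Psi_s$.

\begin{lemma}\label{lem:calc}
At points where $DT\in\cK$ and $\epsilon:=|D^2T|^2+|D^3T|+|D^4T|\le1$,
\[
 \cP W=(Z'-1+E[T])\,W_s+O(\epsilon\,e^{-2\lambda|s|}).
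\]
\end{lemma}
\begin{proof}
Put $p=DT$ and $S=D^2T$. On a function of $(s,y,p)$, the derivative
$\partial_{x_i}$ acts as $\nabla_i+S_{il}\partial_{p_l}$, and
$\partial_{p_l}\nabla_i=\nabla_i\partial_{p_l}-\delta_{il}\partial_s$. Up to terms
$O(\epsilon e^{-2\lambda|s|})$, we therefore have
\begin{align*}
 \cA W&=\cA_p\Phi-(a:S)\Phi_s+2a_{ij}S_{il}\nabla_j\Phi_{p_l}+b_iS_{il}\Phi_{p_l}+S:\cA_p\Psi
 =\cA_p\Phi-S:G+S:\cA_p\Psi,\\
 f(x,W)&=f(x,\Phi)+f_u(x,\Phi)\,S:\Psi .
\end{align*}
By \eqref{eq:front} and \eqref{eq:cell}, the sum of the right sides is
$c(p)W_s-(B:S)\Phi_s$. Replacing the last $\Phi_s$ by $W_s$ makes an error of the
same order. Finally, $W_t=Z'W_s$.
\end{proof}

The next lemma turns this expansion into barriers.

\begin{lemma}\label{lem:barrier}
There are $\lambda,\lambda',M,N,C>0$ depending only on \eqref{eq:rd} and $\cK$, and
for each $\delta\in(0,1]$ there is $\eta_\delta>0$, with the following property. Let
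$\eta:[v_0,\infty)\to(0,\eta_\delta]$ be smooth, with $|\eta'|\le\lambda'\eta$.
Let $T\ge v_0$ be smooth on an open set $O$ up to its boundary. Suppose that, for
one choice of sign,
\begin{equation}\label{eq:hyp}
 DT\in\cK,\qquad |D^2T|^2+|D^3T|+|D^4T|\le\eta(T),\qquad \pm E[T]\ge-\eta(T)
 \qquad\text{in }O .
\end{equation}
Let $Z\ge v_0$ solve $Z'=1\pm N\eta(Z)$, and set
\[
 w^\pm=W\pm M\eta(Z)\,\Omega,\qquad \Omega=\Omega_\lambda(s,x)\ \text{ evaluated with }p=DT(x).
\]
Then $\frac34\le Z'\le\frac54$ and $\pm\cP w^\pm\ge0$ in $O$. Moreover, whenever
$|p-DT(x)|\le\eta(T(x))^{3/8}$,
\begin{equation}\label{eq:sandwich}
\begin{aligned}
 \Phi(s-\delta,x;p)+\eta(Z)\rho(s)&\le w^+\le\Phi(s+\delta,x;p)+C\eta(Z)\rho(s),\\
 \Phi(s-\delta,x;p)-C\eta(Z)\rho(s)&\le w^-\le\Phi(s+\delta,x;p)-\eta(Z)\rho(s).
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Put $\kappa=\frac14\min\{\lambda,\gamma\}$ and $\lambda'=\kappa/2$. We choose
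$\eta_\delta$ last, so we may assume that $N\eta\le\frac14$ and $M\eta\le\alpha$.
The bound on $\eta'$ gives
\begin{equation}\label{eq:slow}
 \eta(T)e^{-2\lambda|s|}\le\eta(Z)\rho(s),\qquad
 \Bigl|\frac{\dd}{\dd t}\eta(Z)\Bigr|\le\kappa\,\eta(Z).
\end{equation}
By \eqref{eq:hyp}, the number $\pm(Z'-1+E[T])$ differs by at most $\eta(T)$ from a
number in $[N\eta(Z),C]$. By \eqref{eq:young},
$W_s\ge\frac12\Phi_s-C\eta(T)e^{-2\lambda|s|}$. So Lemma~\ref{lem:calc} gives
\[
 \pm\cP W\ge\tfrac12N\eta(Z)\Phi_s-C_0\eta(Z)\Omega ,
\]
where $C_0$ does not depend on $M$ or $N$.

Fix $R$ so that $|W|\le\alpha$ for $s\le-R$ and $|W-1|\le\alpha$ for $s\ge R$. Then
\[
 \pm\cP w^\pm=\pm\cP W+M(\partial_t-\cA-V)\bigl(\eta(Z)\Omega\bigr),
\]
where $V$ is a bounded average of $f_u$ that satisfies \eqref{eq:V}. For
$\hat s=s-DT\cdot\chi$, the equation for $\chi$ gives
$|\cA\hat s|\le C\eta_\delta^{1/2}$, and also $|D\hat s|\le C$. Hence, for small
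$\lambda$ and $\eta_\delta$, we have $(\partial_t-\cA)\Omega\ge\frac\lambda2\Omega$
where $s\le-R$. Where $s\ge R$ we have $\Omega=1$. By \eqref{eq:slow}, the last
term in the display is at least $\kappa M\eta(Z)\Omega$ for $|s|\ge R$, and at least
$-CM\eta(Z)$ for $|s|\le R$. Choose $M$ with $\kappa M\ge C_0$ and
$M\Omega\ge2\rho$. Then choose $N$ so that $\frac12N\Phi_s\ge C_0+CM$ for
$|s|\le R$. This gives $\pm\cP w^\pm\ge0$.

It remains to prove \eqref{eq:sandwich}. By \eqref{eq:harnack}, shifting $s$ by
$\delta/2$ changes $\Phi$ by at least $\delta\Phi_s/C$. By \eqref{eq:young}, this
dominates $|D^2T:\Psi|$ up to $C\delta^{-2}\eta(T)^{3/2}e^{-2\lambda|s|}$. Next, move
from $DT$ to $p$ along a segment while shifting $s$ by another $\delta/2$. By
\eqref{eq:young}, $\Phi$ moves in the direction of the shift, up to an error
$C\delta^{-2}\eta(T)^{9/8}e^{-2\lambda|s|}$. For small $\eta_\delta$,
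\eqref{eq:slow} now yields
\[
 \Phi(s-\delta,x;p)-\eta(Z)\rho(s)\le W\le\Phi(s+\delta,x;p)+\eta(Z)\rho(s).
\]
Since $2\rho\le M\Omega\le C\rho$, this implies \eqref{eq:sandwich}.
\end{proof}

We now construct the two profiles for a given regular ray.

\begin{lemma}\label{lem:profiles}
Let $x_0\in\cR$. There are positive smooth $1$-homogeneous functions $\tau_\pm$ on
$\R^n\setminus\{0\}$, equal to $\tau$ in a conic neighborhood of $x_0$, with the
following property. If
\[
 k_\pm=\tau_\pm B(D\tau_\pm):D^2\tau_\pm,\qquad T_\pm=\tau_\pm+k_\pm\log\tau_\pm,
\]
then $\pm E[T_\pm]\ge-C|x|^{-2}\log^2|x|$ for large $|x|$.
\end{lemma}
\begin{proof}
We construct $\tau_\pm$ so that
\begin{equation}\label{eq:defect}
 d_\pm:=\pm(1-c(D\tau_\pm))\ge0,\qquad |Dc(D\tau_\pm)-x/\tau_\pm|^2\le Cd_\pm .
\end{equation}
Recall that $|DF(p)|^2\le CF(p)$ if $F\ge0$ has bounded $C^2$ norm on a ball of
fixed radius about $p$.

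Let $\tau_-=\zeta\tau+(1-\zeta)L|x|$, where $L|x|\ge\tau$ and $\zeta$ is a
$0$-homogeneous cutoff supported in $\cR$ and equal to one near $x_0$. Since
$\tau_-\ge\tau$, the function $F(p)=c(p)-x\cdot p/\tau_-(x)$ is nonnegative. At
$p=D\tau_-(x)$ it equals $d_-$, by Euler's identity. This gives \eqref{eq:defect}
for $\tau_-$.

For $\tau_+$ we modify $c$. Let $e$ be the unit vector in the direction of
$D\tau(x_0)$. Since $D^2c(p)p=0$, there is a conic neighborhood $U$ of $e$ in which
$D^2c(p)$ is positive definite on $p^\perp$. Choose $L$ so large that
\[
 c_1(p)=\tfrac12c(e)\,e\cdot p+L(|p|-e\cdot p)
\]
is at least $2c(p)$ outside $U$. Let $m$ be smooth and convex, with $m(r)=1$ for
$r\le\frac23$ and $m(r)=r$ for $r\ge\frac43$. Put $r=c_1/c$ and $c_+=c\,m(r)$. Then
$c_+\ge c$, with equality near $e$, and
\[
 D^2c_+\ge(m-rm')D^2c+m'D^2c_1 .
\]
The two coefficients are nonnegative and do not vanish together, and the first is
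zero outside $U$. So $D^2c_+(p)$ is positive definite on $p^\perp$ for every $p\ne0$.
Let $\tau_+$ be the support function of $\{c_+\le1\}$. It is smooth, with
$c_+(D\tau_+)=1$ and $Dc_+(D\tau_+)=x/\tau_+$. We have $\tau_+\le\tau$. Equality
holds near $x_0$, because there $c_+(D\tau)=1$. Taking $F=c_+-c$ gives
\eqref{eq:defect} for $\tau_+$.

The function $g=k_\pm\log\tau_\pm$ satisfies $x\cdot Dg=k_\pm$ and
$|D^jg|\le C|x|^{-j}\log|x|$. Taylor's formula gives
\begin{equation}\label{eq:Eprofile}
 E[T_\pm]=\pm d_\pm-\bigl(Dc(D\tau_\pm)-x/\tau_\pm\bigr)\cdot Dg+O(|x|^{-2}\log^2|x|),
\end{equation}
because the two terms $k_\pm/\tau_\pm$ cancel. By \eqref{eq:defect}, the middle term
is at most $d_\pm+C|Dg|^2$ in absolute value.
\end{proof}

\subsection{Lower and upper bounds}\label{subsec:bounds}
\begin{proposition}\label{prop:global}
Let $\eta(v)=C_1v^{-\beta}$ with $\beta>0$. Let $T$ be smooth on $\R^n$ and satisfy
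\eqref{eq:hyp} where $T$ is large. For the minus sign, assume also that
$T(x)\to\infty$ as $|x|\to\infty$. Define $w^\pm$ with $\delta=1$. Then one can choose
$T_0$, $Z(0)$ and $t_0$ so that
\[
 u(t,x)\le w^+(t,x),\qquad\text{respectively}\qquad u(t+t_0,x)\ge w^-(t,x),
\]
whenever $t\ge0$ and $T(x)\ge T_0+2$.
\end{proposition}
\begin{proof}
\textbf{Construction.}
Choose $T_0$ so that Lemma~\ref{lem:barrier} applies in $O=\{T>T_0\}$ and
$\operatorname{supp}u_0\subset\{T<T_0\}$. Take $Z(0)$ so large that
$e^{-2\lambda(Z-T_0)}$ is a small multiple of $\eta(Z)$ for all $t\ge0$.

\smallskip\noindent\textbf{The upper bound.}
By \eqref{eq:sandwich}, $w^+\ge1$ on $\partial O$ and $w^+(0,\cdot)\ge0=u_0$ in $O$.
The comparison principle for bounded functions gives $u\le w^+$ in $O$.

\smallskip\noindent\textbf{The lower bound.}
Let $\zeta$ be a cutoff equal to $0$ below $T_0+1$ and to $1$ above $T_0+2$. Extend
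$w^-$ from $\{T\ge T_0+2\}$ to $\R^n$ by the formula $1-M\eta(Z)+\zeta(T)(W-1)$.
The extension is smooth, since $\Omega=1$ near $\{T=T_0+2\}$. In the added region,
\eqref{H} and \eqref{eq:slow} give
\[
 \cP w^-\le(\kappa-\gamma)M\eta(Z)+Ce^{-2\lambda(Z-T_0)}\le0 .
\]
Also $w^-(0,\cdot)<1$ everywhere, and \eqref{eq:sandwich} shows that
$w^-(0,\cdot)<0$ outside a compact set. By \eqref{I}, $u(t_0,\cdot)\ge w^-(0,\cdot)$
for some $t_0$. Comparison completes the proof.
\end{proof}

For the rest of this subsection and the next, fix $x_0\in\cR$. Choose $\cK$ so that
its interior contains $\Sigma$ and the ranges of $D\tau_\pm$. Let $z(x)\in\R^{n-1}$
be a $0$-homogeneous chart for directions, with $z(x_0)=0$, such that the cone
$\{|z|\le3\}$ lies inside the part of $\cR$ where $\tau_\pm=\tau$. In this cone put
\[
 r(x)=\tau(x)+k(x)\log\tau(x),\qquad \Phi_x(s)=\Phi(s,x;D\tau(x)).
\]

\begin{proposition}\label{prop:bounded}
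There is $C_*$ such that, for $|z|\le3$, large $|x|$, and all $t\ge0$,
\begin{equation}\label{eq:trap}
 \Phi_x(t-r-C_*)-\frac{C_*\rho(t-r)}{(1+t)^{4/3}}\le u(t,x)\le
 \Phi_x(t-r+C_*)+\frac{C_*\rho(t-r)}{(1+t)^{4/3}} .
\end{equation}
\end{proposition}
\begin{proof}
Modify $T_\pm$ in a ball so that they are smooth on $\R^n$. By
Lemma~\ref{lem:profiles} and homogeneity, they satisfy \eqref{eq:hyp} with
$\eta(v)=v^{-4/3}$ for large $|x|$. This $\eta$ is integrable, so $Z(t)=t+O(1)$.
In the cone, $T_\pm=r$ and $|Dr-D\tau|\le C|x|^{-1}\log|x|\le\eta(r)^{3/8}$.
Proposition~\ref{prop:global} and \eqref{eq:sandwich} give the upper bound, and the
lower bound for $t\ge t_0$. For $t\le t_0$ and large $|x|$, the left side of
\eqref{eq:trap} is negative.
\end{proof}

\subsection{Convergence of the phase}
For large $|x|$ in the cone, let $r(x)+\theta_*(x)$ be the first time at which
$u(\cdot,x)=\Phi_x(0)$. By \eqref{eq:trap}, $|\theta_*|\le C_*+1$.

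\begin{lemma}\label{lem:local}
For every $L$, as $x\to\infty$ in $\{|z|\le\frac52\}$,
\[
 \theta_*(x')-\theta_*(x)\to0,\qquad
 u(t,x')-\Phi_{x'}\bigl(t-r(x')-\theta_*(x)\bigr)\to0,
\]
uniformly for $|x'-x|\le L$ and $|t-r(x)|\le L$.
\end{lemma}
\begin{proof}
Take a sequence $x_j\to\infty$ and points $m_j\in\Z^n$ with $|m_j-x_j|\le\sqrt n$.
Along a subsequence, $D\tau(m_j)\to p\in\Sigma$, and $u(t+r(m_j),y+m_j)$ converges
locally uniformly to an entire solution. Also $r(y+m_j)-r(m_j)\to p\cdot y$. By
\eqref{eq:trap} and Lemma~\ref{lem:rigid}(b), the limit is
$\Phi(t-p\cdot y-h,y;p)$ for some $h$. Since $\theta_*$ is bounded and $\Phi_s>0$,
we get $\theta_*(y+m_j)\to h$ locally uniformly in $y$. Both claims follow.
\end{proof}

Since $x\cdot Dr=\tau+k>0$, we may use $(r,z)$ as coordinates for large $|x|$.

\begin{proposition}\label{prop:phase}
As $r\to\infty$, $\theta_*(r,\cdot)$ converges uniformly on $\{|z|\le1\}$ to a
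continuous function.
\end{proposition}
\begin{proof}
Fix $\delta\in(0,1]$. We first choose $\ell_0$ large, and then $r_1\ge2\ell_0^2$
large. Constants below do not depend on $\delta$, $\ell_0$ or $r_1$.

\smallskip\noindent\textbf{Construction.}
Let $\theta_1$ be the mollification, at scale $\ell_0/r_1$, of
$\theta_*(r_1,\cdot)\mathbf 1_{\{|z|\le5/2\}}$. This scale corresponds to distances
$O(\ell_0)$ in $x$. By Lemma~\ref{lem:local}, $\theta_1-\theta_*(r_1,\cdot)\to0$
uniformly on $\{|z|\le2\}$ as $r_1\to\infty$. The matrices
\[
 \widehat B_{ij}=\tau^2B(D\tau)[Dz_i,Dz_j],\qquad
 \widehat Q_{ij}=\tau^2D^2c(D\tau)[Dz_i,Dz_j]
\]
depend only on $z$. The vectors $Dz_i$ form a basis of $x^\perp=Dc(D\tau)^\perp$,
so $\widehat B>0$ by Theorem~\ref{thm:cell}. Extend both matrices from $\{|z|\le2\}$
to $\R^{n-1}$, with bounded derivatives and with $\widehat B$ uniformly elliptic.
Let $\theta(\sigma,z)$ solve
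\begin{equation}\label{eq:phase}
 \theta_\sigma=\widehat B:D_z^2\theta-\tfrac12\widehat Q[D_z\theta,D_z\theta],
 \qquad \theta(0,\cdot)=\theta_1 .
\end{equation}

We use the classical theory of uniformly parabolic equations with quadratic growth
in the gradient \cite[Chapter~V]{LSU}. It gives a global bounded smooth solution.
It also bounds all its derivatives on a unit cylinder in terms of $\sup|\theta|$,
the coefficients and, near $\sigma=0$, the derivatives of the initial datum. The
maximum principle gives $|\theta|\le C_*+1$. Parabolic rescaling preserves the form
of \eqref{eq:phase}, so
\begin{equation}\label{eq:theta}
 |\partial_\sigma^iD_z^j\theta|\le C_{ij}(\sigma+\ell_0^2/r_1^2)^{-i-j/2}
 \qquad(0\le\sigma\le1/r_1).
\end{equation}

Let $O=\{r>r_1,\ |z|<2\}$, and regard $\theta$ as a function of $x\in O$ by setting
$\sigma=1/r_1-1/r$. Choose a smooth $\zeta(z)\ge0$ that vanishes for $|z|\le1$ and
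equals $2C_*+6$ for $|z|=2$. The new profiles are
\[
 T^\pm=r+\theta\mp\zeta(z).
\]

\smallskip\noindent\textbf{Checking the differential inequalities.}
Put $\ell=r(\sigma+\ell_0^2/r_1^2)^{1/2}$ and $J=\ell_0^2+r-r_1$. Then
$J\le\ell^2$, $J\le r$ and $\ell\le r$. We have $|D^jz|\le Cr^{-j}$ and
$|D^j\sigma|\le Cr^{-j-1}$. So \eqref{eq:theta} gives, for $g=\theta\mp\zeta$,
\begin{gather*}
 |D^jg|\le C\ell^{-j}\quad(1\le j\le4),\qquad
 Dc(D\tau)\cdot Dg=\tau^{-1}x\cdot Dg=r^{-2}\theta_\sigma+O(\ell^{-2}r^{-1}),\\
 Dg=\theta_{z_i}Dz_i+O(\ell^{-2}+r^{-1}),\qquad
 D^2g=\theta_{z_iz_j}Dz_i\otimes Dz_j+O(\ell^{-3}+\ell^{-1}r^{-1}).
\end{gather*}
In the cone, \eqref{eq:Eprofile} reads $E[r]=O(r^{-2}\log^2r)$. Expanding
\eqref{eq:E} about $D\tau$, we obtain
\[
 E[T^\pm]=-r^{-2}\theta_\sigma
 +\tau^{-2}\bigl(\widehat B:D_z^2\theta-\tfrac12\widehat Q[D_z\theta,D_z\theta]\bigr)
 +O\Bigl(\frac1{\ell^3}+\frac{\log r}{\ell r}+\frac{\log^2r}{r^2}\Bigr).
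\]
By \eqref{eq:phase}, the explicit terms add up to
$(\tau^{-2}-r^{-2})\theta_\sigma=O(\ell^{-2}r^{-1}\log r)$. Therefore
\[
 |E[T^\pm]|+|D^2T^\pm|^2+|D^3T^\pm|+|D^4T^\pm|\le CJ^{-4/3},\qquad
 |DT^\pm-D\tau|\le CJ^{-1/2}.
\]
Since $T^\pm-r$ is bounded, Lemma~\ref{lem:barrier} applies with
\[
 \eta(v)=C_1(\ell_0^2+v-r_1)^{-4/3},
\]
for a large constant $C_1$ and all large $\ell_0$. We may take $p=D\tau(x)$ in
\eqref{eq:sandwich}. Start the barriers $w^\pm$ at time $t_1=r_1+\ell_0$, with
$Z^\pm(t_1)=t_1\pm2\delta$. Since $\int_{r_1}^\infty\eta=3C_1\ell_0^{-2/3}$, for
large $\ell_0$ we have
\begin{equation}\label{eq:clock}
 |Z^\pm(t)-t|\le3\delta,\qquad \eta(Z^\pm(t))\ge C_1(2t)^{-4/3}\qquad(t\ge t_1).
\end{equation}

\smallskip\noindent\textbf{Checking the boundary conditions.}
We claim that, in $\overline O$,
\begin{equation}\label{eq:initial}
 \Phi_x(t_1-r-\theta-\delta)-\ell_0^{-3}\rho(t_1-r)\le u(t_1,x)
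 \le\Phi_x(t_1-r-\theta+\delta)+\ell_0^{-3}\rho(t_1-r).
\end{equation}
If $r\le r_1+2\ell_0$, then \eqref{eq:theta} gives
$|\theta-\theta_1|\le C/\ell_0\le\delta/2$, and $\rho(t_1-r)\ge e^{-\lambda\ell_0}$.
So \eqref{eq:initial} follows from Lemma~\ref{lem:local} once $r_1$ is large. If
$r\ge r_1+2\ell_0$, then by \eqref{eq:trap} both $u$ and the two values of $\Phi_x$
lie between $0$ and $(Ce^{-\lambda\ell_0}+C_*t_1^{-4/3})\rho(t_1-r)$. This proves the
claim. Now $\eta(Z^\pm(t_1))$ is of order $\ell_0^{-8/3}$, and $\rho$ changes by a
bounded factor under bounded shifts. Hence \eqref{eq:sandwich} and
\eqref{eq:initial} give $w^-\le u\le w^+$ at $t=t_1$.

On $\{|z|=2\}$, the shift $\zeta$ exceeds $|\theta|+C_*+4\delta$. For large $C_1$,
the ordering there follows from \eqref{eq:trap}, \eqref{eq:sandwich} and
\eqref{eq:clock}.

On $\{r=r_1\}$ we have $t-r_1\ge\ell_0$. For large $C_1$ and $\ell_0$, this implies
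\[
 \eta(Z^\pm)\ge Ce^{-2\lambda(t-r_1)}+C_*t^{-4/3}.
\]
So \eqref{eq:sandwich} and \eqref{eq:trap} give $w^+\ge1\ge u$ and
$w^-\le1-\eta(Z^-)\le u$.

\smallskip\noindent\textbf{Comparison.}
It follows that $w^-\le u\le w^+$ in $O$ for all $t\ge t_1$. For $|z|\le1$, this gives
\[
 \Phi_x(t-r-\theta-4\delta)-C\eta(Z^-)\le u(t,x)\le\Phi_x(t-r-\theta+4\delta)+C\eta(Z^+).
\]
Take $t=r+\theta_*$ and let $r\to\infty$. Then $\eta(Z^\pm)\to0$ and
$\sigma\to1/r_1$, so
\[
 \limsup_{r\to\infty}\ \sup_{|z|\le1}\,|\theta_*(r,z)-\theta(1/r_1,z)|\le4\delta .
\]
The function $\theta(1/r_1,\cdot)$ is continuous and independent of $r$. Since
$\delta$ is arbitrary, $\theta_*(r,\cdot)$ is uniformly Cauchy, and its limit is
continuous.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) The definition of $\theta_*$ does not depend on $x_0$. By
Proposition~\ref{prop:phase}, its limit $\theta_\infty$ along rays is a continuous
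$0$-homogeneous function on $\cR$. Put $s_\infty=\theta_\infty+k\log(\tau/|x|)$, so
that $r+\theta_\infty=\tau+k\log|x|+s_\infty$. In each cone $\{|z|\le1\}$,
Lemma~\ref{lem:local} gives the required convergence for $|t-r|\le L$. For
$|t-r|\ge L$, \eqref{eq:trap} bounds the difference by $Ce^{-\lambda L}+o(1)$. Let
$L\to\infty$, and cover $\Gamma\setminus\{0\}$ by finitely many such cones.

(ii) For $p\in\Sigma$, the function $T(x)=p\cdot x$ has $E[T]=0$. Apply
Proposition~\ref{prop:global} with the plus sign and $\eta(v)=v^{-4/3}$. The choices
in its proof can be made independently of $p$. Taking a maximizer in \eqref{eq:tau},
we get $u(t,x)\le Ce^{\lambda(t-\tau(x))}$ for large $|x|$. This proves the lower
bound on $t$.

For the upper bound, let $j$ be a standard mollifier, and for large $|x|$ put
\[
 F(x,h)=\int_{\R^n}\tau(x+hy)j(y)\dd y,\qquad T(x)=F(x,|x|^{1/2}).
\]
Since $\tau$ is Lipschitz, $|T-\tau|\le C|x|^{1/2}$ and $|D^iT|\le C|x|^{(1-i)/2}$ for
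$1\le i\le4$. The function $F$ is $1$-homogeneous in $(x,h)$, so
\[
 \tau(x)\,c(DT)\ge x\cdot DT=T-\tfrac12|x|^{1/2}F_h\ge\tau(x)-C|x|^{1/2}.
\]
Thus $DT$ stays in a compact subset of $\R^n\setminus\{0\}$, and
$-E[T]\ge-C|x|^{-1/2}$. Proposition~\ref{prop:global} applies with the minus sign
and $\eta(v)=C_1v^{-1/2}$, for which $Z(t)\ge t-C\sqrt t$. By \eqref{eq:sandwich},
\[
 u(t+t_0,x)\ge1-Ce^{-2\lambda(Z(t)-T(x))}-CZ(t)^{-1/2}\qquad\text{if }Z(t)\ge T(x).
\]
The right side exceeds $\mu$ when $|x|$ is large and $t\ge\tau(x)+C\sqrt{|x|}$.
\end{proof}

\end{document}
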